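\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\one}{\mathbf 1}
\newcommand{\bE}{\mathbf E}
\newcommand{\bI}{\mathbf I}
\newcommand{\br}{\mathbf r}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\sd}{\,\Delta\,}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dorb}{\dist(\bE,\mathcal O(\bE^\star))}
\newcommand{\Sl}{\operatorname{Sl}}

\title[Maximizers in Brascamp-Lieb-Luttinger inequalities]
{Maximizers and Stability in Brascamp-Lieb-Luttinger Inequalities for All Admissible Data}
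\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The tuples of sets that achieve equality in the rearrangement inequality of Rogers and Brascamp-Lieb-Luttinger are determined in every dimension, with neither genericity nor strict admissibility assumed. In dimension one, admissibility forces the sets to be compatibly centered intervals, as conjectured by Christ and Flock. A stability inequality is proved for all admissible one-dimensional data, and its optimal exponent is read off from the faces of an associated polytope. In higher dimensions, the same polytope decides whether maximizers are built from ellipsoids, from centrally symmetric convex bodies, or from arbitrary convex bodies. This solves a problem posed by Christ and O'Neill.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cL=(L_j:j\in J)$ be a finite family of linear forms on $\R^m$. For $d\ge1$, each form $L(x)=\sum_k a_kx_k$ is also regarded as a mapping $(\R^d)^m\to\R^d$, given by the same formula. To a tuple $\bE=(E_j:j\in J)$ of measurable subsets of $\R^d$ with finite positive measures, associate
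\[
\Omega(\bE)=\{x\in(\R^d)^m: L_j(x)\in E_j\text{ for all }j\in J\},
\qquad \Phi(\bE)=|\Omega(\bE)|.
\]
Let $E_j^\star$ be the closed ball about the origin having the same measure as $E_j$, and put $\bE^\star=(E_j^\star:j\in J)$. The inequality of Rogers \cite{rogers} and of Brascamp, Lieb, and Luttinger \cite{BLL} asserts that the deficit
\begin{equation}\label{eq:BLL}
\cD(\bE)=\Phi(\bE^\star)-\Phi(\bE)
\end{equation}
is nonnegative. We call $\bE$ a maximizer if $\cD(\bE)=0$. The functional $\Phi$ is invariant under the symmetries $E_j\mapsto\psi(E_j)+L_j(v)$, where $\psi\in\Sl(d)$ and $v\in(\R^d)^m$. Which maximizers are there besides the images of $\bE^\star$ under these symmetries? And how close to a maximizer must a tuple with small deficit be?

The model case is the Riesz-Sobolev inequality, for which the forms are $x_1$, $x_2$, $x_1+x_2$. Here Burchard \cite{burchard} answered the first question. If the radii of the three balls satisfy the strict triangle inequalities, maximizers consist of homothetic ellipsoids. If one radius is the sum of the other two, they consist of homothetic convex sets. If one radius is larger still, then part of the corresponding set is arbitrary. The first two regimes have analogues for general $\cL$, called strict and weak admissibility, and together they make up the admissible range.

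Burchard's thesis \cite{burchardthesis} extends the analysis to $|J|=m+1$. Christ and Flock \cite{CF} treated all admissible data with $(m,d)=(2,1)$, and conjectured that their theorem holds for every $m$. For $d=1$ and arbitrary $m$, Christ \cite{christ} characterized maximizers and proved a quadratic stability inequality. He assumed strict admissibility together with a genericity condition, which he suggested might be unnecessary. Christ and O'Neill \cite{CO} obtained corresponding results for strictly admissible data with $d\ge2$, and stated the determination of maximizers for weakly admissible data and general $(m,d)$ as an open problem.

This paper answers the first question for all $m$ and $d$. For $d=1$ it also answers the second, with the optimal exponent, throughout the admissible range.

\section{Definitions and hypotheses}

Throughout, the forms $L_j$ are nonzero, no two of them are proportional, and together they span $(\R^m)^*$. Sets differing by a null set are identified. $\B$ is the closed unit ball of $\R^d$. A tuple $\bE$ has \emph{size} $\br=(r_j)\in(0,\infty)^J$ if $E_j^\star=r_j\B$ for every $j$. For $J'\subset J$, the symbols $\Omega_{J'},\Phi_{J'},\cD_{J'}$ refer to the subfamily indexed by $J'$.

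A \emph{circuit} is a minimal set $S\subset J$ for which $(L_j:j\in S)$ is linearly dependent. It has at least three elements, and it carries a relation $\sum_{j\in S}\lambda_jL_j=0$, unique up to a constant factor, in which no $\lambda_j$ vanishes. These relations span all linear relations among the $L_j$. Join two indices if they lie in a common circuit, and call the connected components \emph{blocks}. The spans of the blocks form a direct sum. Hence, after a linear change of variables, forms from different blocks depend on disjoint sets of coordinates, and $\Phi$ is a product with one factor for each block.

\begin{definition}
$\cL$ is \emph{nondegenerate} if no block is a singleton, that is, if each $L_j$ lies in the span of the other forms. It is \emph{irreducible} if it is nondegenerate and has only one block.
\end{definition}

\begin{definition}
Define the polytope $\cK$ and its faces $F_j$ by
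\[
\cK=\{x\in\R^m:|L_j(x)|\le r_j\text{ for all }j\in J\},\qquad
F_j=\{x\in\cK:L_j(x)=r_j\}.
\]
An index $j$ is \emph{slack} if $F_j=\emptyset$. Otherwise, put $\kappa_j=m-\dim F_j$. The pair $(\cL,\br)$ is \emph{admissible} if no index is slack, and \emph{strictly admissible} if moreover $\kappa_j=1$ for every $j$. It is \emph{weakly admissible} if it is admissible but not strictly so.
\end{definition}

Nondegeneracy and admissibility have the same meaning as in \cite{christ}. Because no two forms are proportional, $\kappa_j=1$ if and only if
\begin{equation}\label{eq:facet}
\text{some $x\in\R^m$ satisfies $L_j(x)=r_j$ and $|L_i(x)|<r_i$ for all $i\ne j$.}
\end{equation}
In particular, strict admissibility is an open condition on $\br$. The definition of strict admissibility in \cite{christ,CO} consists of \eqref{eq:facet} and a second condition, on the derivative of a kernel. Lemma~\ref{lem:kernel} shows that the second condition is automatic. The genericity hypothesis of \cite{christ} requires that exactly $m$ of the constraints defining $\cK$ be tight at each vertex. It will not be used.

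\begin{definition}
For $d=1$,
\[
\dorb=\inf_{v\in\R^m}\ \max_{j\in J}\big|E_j\sd(E_j^\star+L_j(v))\big|.
\]
\end{definition}

\section{Main results}

\begin{theorem}\label{thm:unique}
Let $d=1$, let $\cL$ be nondegenerate, and let $(\cL,\br)$ be admissible. A tuple $\bE$ of size $\br$ is a maximizer if and only if there is $v\in\R^m$ such that $E_j=E_j^\star+L_j(v)$ for all $j\in J$.
\end{theorem}

This proves the conjecture of \cite{CF}, without the assumption made there that any $m$ of the forms are independent. It follows from a quantitative statement, since the infimum defining the distance is attained.

\begin{theorem}\label{thm:stable}
Let $d=1$, let $\cL$ be nondegenerate, and let $(\cL,\br)$ be admissible. Set
\[
p=\max\big(2,\ \max_{j\in J}\kappa_j\big).
\]
There is $c>0$ such that every tuple $\bE$ of size $\br$ satisfies
\begin{equation}\label{eq:stable}
\Phi(\bE)\le\Phi(\bE^\star)-c\,\dorb^p.
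\end{equation}
For each such $(\cL,\br)$, the inequality is false with any smaller exponent. For strictly admissible data $p=2$, and one constant $c$ serves for all $\br$ in any given compact set of strictly admissible sizes.
\end{theorem}

The last sentence is the main theorem of \cite{christ} with the genericity hypothesis deleted. Always $2\le p\le m$. The value $p=m$ occurs for the forms $x_1,\dots,x_m$, $x_1+\dots+x_m$ when the last radius is the sum of the others.

\begin{theorem}\label{thm:higher}
Let $d\ge2$, let $\cL$ be irreducible, and let $(\cL,\br)$ be admissible. The maximizers of size $\br$ are exactly the following tuples, where $v\in(\R^d)^m$ is arbitrary and $\cC\subset\R^d$ is a convex body with $|\cC|=|\B|$.
\begin{enumerate}
\item[(a)] If $\cK$ is not a parallelepiped: $E_j=r_j\cC+L_j(v)$, where $\cC$ is an ellipsoid centered at $0$.
\item[(b)] If $\cK$ is a parallelepiped, and no $q\in\cK$ satisfies $|L_j(q)|=r_j$ for all $j$: $E_j=r_j\cC+L_j(v)$, where $\cC=-\cC$.
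\item[(c)] If $\cK$ is a parallelepiped, and $q\in\cK$ satisfies $|L_j(q)|=r_j$ for all $j$: $E_j=L_j(q)\cC+L_j(v)$, with no further condition on $\cC$.
\end{enumerate}
\end{theorem}

Burchard's borderline case belongs to (c). The forms $x_1,x_2,x_1+x_2,x_1-x_2$ with $\br=(1,1,2,2)$ belong to (b). Strictly admissible data belong to (a), as do weakly admissible examples such as $x_1,x_2,x_1+x_2,x_3,x_1+x_3$ with $\br=(1,1,1,1,2)$.

For strictly admissible data the conclusion of (a) is due to Christ and O'Neill, and we give an independent proof. Irreducibility is not listed among the hypotheses in the arXiv version of \cite{CO}, but it is needed: in a product of two Riesz-Sobolev forms, each factor may use its own ellipsoid.

The remaining hypotheses can now be removed.

\begin{corollary}\label{cor:all}
Let $d\ge1$, let $\cL,\br$ be arbitrary, and let $J^\circ$ be the set of indices that are not slack. A tuple $\bE$ of size $\br$ is a maximizer if and only if both of the following hold.
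\begin{enumerate}
\item[(i)] On each block of $(L_j:j\in J^\circ)$ that is not a singleton, $\bE$ has the form given by Theorem~\ref{thm:unique} or Theorem~\ref{thm:higher}.
\item[(ii)] For each slack $j$, $L_j(x)\in E_j$ for almost every $x\in\Omega_{J^\circ}(\bE)$.
\end{enumerate}
\end{corollary}

Two quantitative questions are not settled here. We do not determine how the constant in \eqref{eq:stable} degenerates as $\br$ approaches a weakly admissible size, and we prove no stability inequality for $d\ge2$.

\medskip
The proof of Theorem~\ref{thm:stable} starts as in \cite{christRS,christ}. A flow reduces matters to tuples near $\bE^\star$, and $\Phi$ is then expanded multilinearly. In \cite{christ}, cancellation is produced for one set at a time by a translation. We instead expand about a tuple of intervals adapted to $\bE$, which produces cancellation for all the sets at once. The only geometric input needed for the higher order terms is a strict triangle inequality. The adapted intervals are handled by the quantitative Brunn-Minkowski inequality. For weakly admissible data, we first discard the constraints that do not define facets of $\cK$, and then recover the information in them by a sumset argument.

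For $d\ge2$ we follow Burchard \cite{burchard} in applying the one-dimensional theorem to slices and studying midpoints of chords. This is done only for maximizers close to balls, and a connectedness argument does the rest.

The letters $c,C$ denote positive constants, independent of $\bE$, that may change from line to line.

\section{Flows and kernels}

Extend $\Phi$ to functions by $\Phi(\mathbf g)=\int\prod_j g_j\circ L_j$. Suppose that $|g_j|\le1$ and $\|g_j\|_1\le R$ for all $j$. If $(L_j:j\in S)$ is linearly independent, then
\begin{equation}\label{eq:basic}
|\Phi(\mathbf g)|\le C_R\prod_{j\in S}\|g_j\|_1 .
\end{equation}
Indeed, extend this subfamily to a basis within $\cL$, use the basis as coordinates, and bound the other factors by $1$. This argument is valid for any spanning family of nonzero forms.

Let $K_{j,\bE}(t)$ be the $(m-1)d$-dimensional measure of
\[
\{x:L_j(x)=t,\ L_i(x)\in E_i\text{ for all }i\ne j\},
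\]
normalized so that $\Phi(\bE)=\int_{E_j}K_{j,\bE}$. Write $K_j=K_{j,\bE^\star}$. The restrictions to $\ker L_j$ of the other forms are nonzero and span its dual. So \eqref{eq:basic} applies on each slice too, and for tuples of bounded size, telescoping gives
\begin{equation}\label{eq:lip}
|\Phi(\bE)-\Phi(\bE')|+\|K_{j,\bE}-K_{j,\bE'}\|_\infty\le C\max_i|E_i\sd E_i'|.
\end{equation}

We use the following form of the flow of \cite{BLL}, taken from \cite[Proposition 4.1]{christ}.

\begin{proposition}\label{prop:flow}
There are maps $E\mapsto E(t)$, $0\le t\le1$, on subsets of $\R$ of finite measure, such that $E(0)=E$, $E(1)=E^\star$, $|E(t)|=|E|$, and $|E(t)\sd E'(t)|\le|E\sd E'|$. The map $t\mapsto\one_{E(t)}$ is continuous in $L^1$, and $t\mapsto\Phi(\bE(t))$ is nondecreasing for every tuple $\bE$.
\end{proposition}

\begin{lemma}\label{lem:local}
Let $d=1$. If $\cD(\bE)\ge c\,\dorb^p$ for all $\bE$ of size $\br$ with $\dorb\le\delta$, then the same holds for all $\bE$ of size $\br$, with a constant depending only on $c,\delta,p$ and an upper bound for $\max_j r_j$.
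\end{lemma}

\begin{proof}
If the distance exceeds $\delta$, then it equals $\delta$ at some time $t$ along the flow, and $\cD(\bE)\ge\cD(\bE(t))\ge c\delta^p$. The distance never exceeds $4\max_jr_j$.
\end{proof}

\begin{lemma}\label{lem:path}
Let $d\ge2$ and $\delta>0$. Each maximizer $\bE$ can be joined, by an $L^1$-continuous path of maximizers of the same size, to a tuple $\bE'$ with $\max_j|E_j'\sd E_j^\star|<\delta$.
\end{lemma}

\begin{proof}
Fix an orthonormal frame containing a vector $\theta$. For finite unions of boxes in this frame, apply Proposition~\ref{prop:flow} on each line parallel to $\theta$. The resulting flow is contractive, and $\Phi$ is nondecreasing along it by Fubini's theorem. By density and \eqref{eq:lip} it extends to all sets of finite measure, and joins each tuple to its Steiner symmetrization.

Any one set can be brought arbitrarily close to its ball by finitely many Steiner symmetrizations \cite{BLL}, and further symmetrizations do not increase the distance to that ball. Treat the sets $E_j$ in turn, and concatenate the paths.
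\end{proof}

For $x\in(\R^d)^m$ and $\theta\in\R^d$ write $\theta\cdot x=(\theta\cdot x_k)_k\in\R^m$. For $y\in\R^m$ write $y\theta=(y_k\theta)_k\in(\R^d)^m$. Since $L(\theta\cdot x)=\theta\cdot L(x)$,
\begin{equation}\label{eq:Kd}
\Omega(\bE^\star)=\{x:\theta\cdot x\in\cK\text{ for every unit vector }\theta\}.
\end{equation}
This set contains $y\theta$ whenever $y\in\cK$ and $|\theta|\le1$. Hence its image under any linear form $\ell$ is the ball $(\max_\cK\ell)\B$.

\begin{lemma}\label{lem:kernel}
Let $d\ge1$, let $\cL$ be nondegenerate, and let $(\cL,\br)$ be strictly admissible. Then $K_j$ is radial and log-concave, and as a function of the radius it satisfies $0<K_j(r_j)<K_j(0)$. Moreover, it is Lipschitz and strictly decreasing near $r_j$, with negative one-sided derivatives there.
\end{lemma}

\begin{proof}
Log-concavity follows from the Brunn-Minkowski inequality, and positivity near $r_j$ from \eqref{eq:facet}. It remains to exclude $K_j(r_j)=K_j(0)$, since the last assertion then follows from the concavity of $\log K_j$.

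Suppose equality holds, and fix a unit vector $\theta$. The slices of $\Omega(\bE^\star)$ on which $L_j$ equals $r_j\theta$, $0$, $-r_j\theta$ have the same positive volume, and the middle one contains the Minkowski average of the other two. By the equality case of the Brunn-Minkowski inequality, they are translates of one another. Applying $x\mapsto\theta\cdot x$ gives $F_j=P+z$ for some $z\in\R^m$, where $P=\cK\cap\ker L_j$.

Thus $\cK$ contains the prism $P+[-z,z]$. No slice of $\cK$ parallel to $P$ has larger volume than $P$, so $\cK$ equals this prism. All its facets other than $\pm F_j$ are parallel to $z$. Therefore $L_i(z)=0$ for every $i\ne j$, while $L_j(z)=r_j$. This contradicts nondegeneracy.
\end{proof}

\section{Translated intervals}

In this section and the next, $d=1$, $\cL$ is nondegenerate, and $\br^0$ is a fixed strictly admissible size. The parameter $\delta>0$ is sufficiently small in terms of $\cL$ and $\br^0$, and $\br$ satisfies $\max_j|r_j-r_j^0|\le\delta$. Constants are independent of $\delta$ and $\br$.

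Figalli, Maggi, and Pratelli \cite{FMP} proved that convex bodies $A,B\subset\R^m$ of equal volume satisfy
\begin{equation}\label{eq:FMP}
\big|\tfrac12(A+B)\big|\ge|A|+c_m|A|^{-1}\min_{v\in\R^m}|A\sd(B+v)|^2 .
\end{equation}
Inserting this into the convexity argument of \cite[\S5]{christ} gives the following.

\begin{proposition}\label{prop:intervals}
If $I_j=[-r_j,r_j]+w_j$ with $|w_j|\le\delta$, then
\[
\cD(\bI)\ge c\inf_{v\in\R^m}\max_j|w_j-L_j(v)|^2.
\]
\end{proposition}

\begin{proof}
Let $\cK(w)=\Omega(\bI)$. Then $\cK(-w)=-\cK(w)$ and $\frac12(\cK(w)+\cK(-w))\subset\cK(0)$. By \eqref{eq:FMP}, there is $v$ such that
\[
\cD(\bI)\ge c|\cK(w)\sd\cK(w')|^2,\qquad w_j'=-w_j+L_j(v).
\]
Since $v$ attains the minimum in \eqref{eq:FMP}, comparison with $v=0$ shows that this symmetric difference has measure $O(\delta)$. Therefore $v\to0$ uniformly as $\delta\to0$.

By \eqref{eq:facet} for $\br^0$, for each $j$ there is a fixed ball, centered on the hyperplane $L_j=r_j^0$, in which the $j$th constraint is the only one that affects $\cK(w)$ or $\cK(w')$. The part of this ball where $L_j$ lies between $r_j+w_j$ and $r_j+w_j'$ belongs to the symmetric difference. Its measure is at least $c|w_j-w_j'|=2c|w_j-L_j(v/2)|$.
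\end{proof}

\section{Perturbation analysis}\label{sec:pert}

Let $\bE$ have size $\br$ and satisfy $|E_j\sd E_j^\star|\le\delta$ for all $j$. Compress each set toward the origin by defining
\[
b_j^+=|E_j\cap(0,\infty)|,\qquad b_j^-=-|E_j\cap(-\infty,0)|,\qquad I_j=[b_j^-,b_j^+].
\]
Then $|I_j|=|E_j|$ and $|b_j^\pm\mp r_j|\le\delta$.

\begin{proposition}\label{prop:compress}
$\Phi(\bE)\le\Phi(\bI)-c\sum_j|E_j\sd I_j|^2$.
\end{proposition}

\begin{proof}
Let $g_j=\one_{E_j}-\one_{I_j}$. This function is nonpositive on $I_j$ and nonnegative elsewhere. It satisfies $\|g_j\|_1\le C\delta$, and it has integral zero over each of the two half-lines. Define
\[
W_j=\int\min\big(1,\dist(t,\partial I_j)\big)\,|g_j(t)|\,dt,\qquad W=\sum_jW_j .
\]
The points within distance $\|g_j\|_1/8$ of $\partial I_j$ carry at most half of the mass of $|g_j|$. Hence
\begin{equation}\label{eq:W}
\|g_j\|_1^2\le16W_j .
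\end{equation}
By multilinearity,
\[
\Phi(\bE)=\Phi(\bI)+\sum_j\int K_{j,\bI}\,g_j+\sum_{|S|\ge2}T_S,
\]
where $T_S=\int\prod_{j\in S}g_j\circ L_j\prod_{j\notin S}\one_{I_j}\circ L_j$. We show that the first sum is at most $-cW$ and that each $T_S$ is $O(\delta W)$. By \eqref{eq:W}, this suffices.

\smallskip
\emph{First order terms.} The function $k=K_{j,\bI}$ is log-concave. By \eqref{eq:lip}, it is uniformly within $C\delta$ of the kernel $K_j$ associated to $\br^0$. By Lemma~\ref{lem:kernel}, there is a fixed $s\in(0,r_j^0)$ such that, for small $\delta$,
\[
k(0)\ge(1+c)k(s),\qquad k(b_j^+)\ge c,\qquad b_j^+-s\ge c .
\]
By concavity, $\log k$ has slope at most $-c$ to the right of $s$, wherever it is finite, and $k\ge k(s)$ on $[0,s]$. Consequently
\[
\big(k(t)-k(b_j^+)\big)\operatorname{sgn}(t-b_j^+)\le-c\min(1,|t-b_j^+|)\qquad\text{for }t\ge0 .
\]
We have $\int_0^\infty kg_j=\int_0^\infty(k-k(b_j^+))g_j$, and the negative half-line is treated in the same way. Thus $\int kg_j\le-cW_j$.

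\smallskip
\emph{Localization.} Suppose that $L_k=aL_i+bL_j$ with $i,j,k$ distinct, so that $ab\ne0$. Applying \eqref{eq:facet} to each of these three indices shows that $|a|r_i^0$, $|b|r_j^0$, $r_k^0$ satisfy the strict triangle inequalities. Hence $\pm ar_i^0\pm br_j^0\ne\pm r_k^0$ for all choices of signs.

Let $N_j^\pm$ be the closed interval of radius $\eta$ about $\pm r_j^0$, and let $N_j=N_j^+\cup N_j^-$. Fix $\eta>0$ small compared with $1$ and with all the $r_j^0$, and so small that for every relation of this type,
\begin{equation}\label{eq:sep}
s\in N_i,\ t\in N_j\quad\Longrightarrow\quad as+bt\notin N_k .
\end{equation}
We may assume that $4\delta\le\eta$. Write $g_j=g_j^++g_j^-+g_j^0$, where $g_j^\pm=g_j\one_{N_j^\pm}$. Using the vanishing of the integral of $g_j$ over each half-line, we obtain
\begin{equation}\label{eq:pieces}
\|g_j^0\|_1\le CW,\qquad\Big|\int g_j^\pm\Big|\le CW,\qquad\int|t-b_j^\pm|\,|g_j^\pm(t)|\,dt\le W .
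\end{equation}
Expand $T_S$ accordingly. Any two forms are independent, so by \eqref{eq:basic} every term containing a factor $g_j^0$ is $O(\delta W)$. It remains to treat terms in which each $g_j$ has been replaced by $g_j^+$ or $g_j^-$.

\smallskip
\emph{Terms of order at least three.} Choose distinct $i,j,k\in S$. If $L_i,L_j,L_k$ are dependent, the integrand vanishes identically by \eqref{eq:sep}. If they are independent, then \eqref{eq:basic} and \eqref{eq:W} give the bound $C\|g_i\|_1\|g_j\|_1\|g_k\|_1\le C\delta W$.

\smallskip
\emph{Second order terms.} Let $S=\{i,j\}$, and take both signs to be $+$; the other cases are identical. In coordinates $(s,t,z)\in\R\times\R\times\R^{m-2}$ with $s=L_i$ and $t=L_j$, write $L_k=\alpha_ks+\beta_kt+\ell_k(z)$. The term in question is a constant multiple of $\iint M(s,t)g_i^+(s)g_j^+(t)\,ds\,dt$, where
\[
M(s,t)=\prod_{\substack{k\notin S\\ \ell_k=0}}\one_{I_k}(\alpha_ks+\beta_kt)
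\int_{\R^{m-2}}\prod_{\ell_k\ne0}\one_{I_k}\big(\alpha_ks+\beta_kt+\ell_k(z)\big)\,dz .
\]
The integral is interpreted as $1$ if $m=2$. The first product is constant on the rectangle $N_i^+\times N_j^+$, by \eqref{eq:sep} and because $\partial I_k\subset N_k$. The nonzero forms $\ell_k$ span $(\R^{m-2})^*$, so by \eqref{eq:basic} and telescoping the integral is bounded and Lipschitz in $(s,t)$. On the rectangle we therefore have
\[
M(s,t)=M(b_i^+,b_j^+)+O\big(|s-b_i^+|+|t-b_j^+|\big),
\]
and \eqref{eq:pieces} shows that the term is $O(\delta W)$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:stable} for strictly admissible data]
If $\dorb\le\delta/2$, translate so that $|E_j\sd E_j^\star|\le\delta$ for all $j$. Let $w_j$ be the center of $I_j$. Propositions~\ref{prop:intervals} and \ref{prop:compress} give
\[
\cD(\bE)\ge c\max_j|E_j\sd I_j|^2+c\inf_v\max_j|w_j-L_j(v)|^2\ge c\,\dorb^2 .
\]
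Lemma~\ref{lem:local} removes the restriction on the distance. The constant is uniform for $\br$ near $\br^0$, and hence on compact sets of strictly admissible sizes.
\end{proof}

\section{Weakly admissible data}

\subsection{Discarding constraints}\label{sec:discard}
In this subsection $d$ is arbitrary. Let $J_1$ be the set of indices $j$ for which $F_j$ is a facet of $\cK$. The constraints indexed by $J_1$ suffice to define $\cK$, so the corresponding forms span $(\R^m)^*$. By \eqref{eq:Kd}, these constraints also suffice to define $\Omega(\bE^\star)$. Thus whenever $J_1\subset J'\subset J$,
\begin{equation}\label{eq:split}
\cD(\bE)=\cD_{J'}(\bE)+|\Omega_{J'}(\bE)\setminus\Omega(\bE)|,
\end{equation}
and both terms on the right are nonnegative.

Now let $\cL$ be nondegenerate and $(\cL,\br)$ admissible. Let $\alpha$ range over the blocks of the subfamily $(L_i:i\in J_1)$. Choose coordinates $x=(x_\alpha)$ so that $L_i$ depends only on $x_\alpha$ for $i\in\alpha$, and so that $x_\alpha=L_i$ if $\alpha=\{i\}$. Then
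\[
\cK=\prod_\alpha\cK_\alpha,\qquad\Omega_{J_1}(\bE)=\prod_\alpha\Omega_\alpha(\bE),
\]
where each factor is taken in its own variables. Call $\alpha$ \emph{large} if it is not a singleton. Each large block is irreducible and strictly admissible.

For $j\notin J_1$, write $L_j(x)=\sum_{\alpha\in\cA_j}L_{j\alpha}(x_\alpha)$ with every $L_{j\alpha}\ne0$. Let $h_{j\alpha}=\max_{\cK_\alpha}L_{j\alpha}$, and let $\kappa_{j\alpha}$ be the codimension of the face of $\cK_\alpha$ on which this maximum is attained. Admissibility gives
\begin{equation}\label{eq:add}
r_j=\sum_{\alpha\in\cA_j}h_{j\alpha},\qquad\kappa_j=\sum_{\alpha\in\cA_j}\kappa_{j\alpha}.
\end{equation}
If $\cA_j$ has only one element, that block is large, because no two forms are proportional. By nondegeneracy, each singleton block belongs to some $\cA_j$, and then necessarily $|\cA_j|\ge2$.

Let $\nu_{j\alpha}$ be the density of the pushforward under $L_{j\alpha}$ of Lebesgue measure on $\Omega_\alpha(\bE)$. Let $\nu_j$ be the convolution of the $\nu_{j\alpha}$ over $\alpha\in\cA_j$. By \eqref{eq:split} with $J'=J_1$,
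\begin{equation}\label{eq:escape}
\prod_{\alpha\notin\cA_j}|\Omega_\alpha(\bE)|\cdot\int_{\R^d\setminus E_j}\nu_j\ \le\ \cD(\bE).
\end{equation}

\subsection{Two lemmas}
For the rest of this section, $d=1$. The first lemma will be applied to the large blocks.

\begin{lemma}\label{lem:density}
Let $m\ge2$, let $\ell\ne0$ be a linear form, and let $h=\max_\cK\ell$ be attained on the face $G$, of codimension $\kappa$. Suppose that $|E_i\sd E_i^\star|\le\tau$ for all $i$, where $\tau>0$ is small. Then there is $A\subset[-h,h]$ with $|A|\ge2h-C\tau$ such that the pushforward under $\ell$ of Lebesgue measure on $\Omega(\bE)$ has density at least $c\tau^{\kappa-1}$ on $A$.
\end{lemma}

\begin{proof}
Let $P_t=\cK\cap\{\ell=t\}$ and $s=h-|t|>0$. The slice $P_t$ contains $\pm\frac{|t|}hG+\frac shP_0$. It therefore contains an $(m-1)$-dimensional ball of radius $cs$, and its $(m-1)$-dimensional volume satisfies $|P_t|\ge cs^{\kappa-1}$.

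Suppose that $L_i$ is not proportional to $\ell$. Then $L_i(P_t)$ is a subinterval of $E_i^\star$ of length at least $cs$. Consider the two cones in $P_t$ whose base is a level set of $L_i$ and whose apexes maximize and minimize $L_i$. Comparing their volumes with $|P_t|$ shows that the pushforward under $L_i$ of the measure on $P_t$ has density at most $C|P_t|/s$. Hence
\[
|\{x\in P_t:L_i(x)\notin E_i\}|\le C\tau|P_t|/s .
\]
If $s\ge C_1\tau$ with $C_1$ a large constant, these sets together occupy at most half of $P_t$.

At most one form $L_i$ is a multiple $\lambda\ell$. Take $A=[-h+C_1\tau,h-C_1\tau]$, and if there is such a form, delete those $t$ for which $\lambda t\notin E_i$. This deletes a set of measure $O(\tau)$.
\end{proof}

The second lemma adapts the usual proof of $|A+B|\ge|A|+|B|$, in which extreme points are translated. Here an average over nearly extreme points takes their place. For two summands it is a local, continuous relative of the robust $3k-4$ theorem of Shao and Xu \cite{SX}.

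\begin{lemma}\label{lem:sum}
Let $n\ge2$, let $h_1,\dots,h_n,\Lambda>0$, and put $H=\sum_kh_k$. There are $\delta_0>0$ and $C<\infty$ with the following property. Suppose that $0<\tau\le\delta_0$, and that $A_1,\dots,A_n,B\subset\R$ satisfy
\begin{gather*}
|A_k\sd[-h_k,h_k]|\le\delta_0,\qquad|A_k|\ge2h_k-\Lambda\tau,\qquad|B|=2H,\\
\int_{\R\setminus B}\one_{A_1}*\dots*\one_{A_n}\le\Lambda\tau^n .
\end{gather*}
Then there are $u_1,\dots,u_n\in\R$ such that
\[
\big|A_k\sd([-h_k,h_k]+u_k)\big|\le C\tau,\qquad\big|B\sd([-H,H]+\textstyle\sum_ku_k)\big|\le C\tau .
\]
\end{lemma}

\begin{proof}
Let $\eta=\frac12\min_kh_k$ and $Z=[-H+\eta,H-\eta]$. The convolution is uniformly within $C\delta_0$ of the convolution of the indicator functions of the intervals $[-h_k,h_k]$. It is therefore at least $c$ on $Z$, and so $|Z\setminus B|\le C\tau$.

For $k<n$, let $T_k^+$ and $T_k^-$ be the rightmost and leftmost portions of $A_k$ of measure $\tau$. By Fubini's theorem,
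\[
\int_{T_1^\pm\times\dots\times T_{n-1}^\pm}|(a_1+\dots+a_{n-1}+A_n)\setminus B|\,da\le\Lambda\tau^n .
\]
Thus there are $a_k^\pm\in T_k^\pm$ such that the sums $s^\pm=\sum_{k<n}a_k^\pm$ satisfy $|(s^\pm+A_n)\setminus B|\le\Lambda\tau$. Moreover,
\begin{equation}\label{eq:quantile}
|A_k\setminus[a_k^-,a_k^+]|\le2\tau,\qquad\pm a_k^\pm\ge h_k-2\delta_0 .
\end{equation}
The three sets
\begin{equation}\label{eq:three}
s^-+(A_n\cap(-\infty,0)),\qquad Z\cap[s^-,s^+],\qquad s^++(A_n\cap(0,\infty))
\end{equation}
are disjoint, and each lies in $B$ apart from a set of measure $O(\tau)$. Hence
\begin{equation}\label{eq:middle}
|Z\cap[s^-,s^+]|\le2(H-h_n)+C\tau .
\end{equation}
By \eqref{eq:quantile}, $\pm s^\pm\ge H-h_n-2n\delta_0$. If either of $s^\pm$ were outside $Z$, the left side of \eqref{eq:middle} would be at least $2(H-h_n)+\eta-2n\delta_0$, which is impossible for small $\delta_0$. So $[s^-,s^+]\subset Z$, and \eqref{eq:middle} becomes
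\[
\sum_{k<n}(a_k^+-a_k^--2h_k)\le C\tau .
\]
By \eqref{eq:quantile}, each summand is at least $-C\tau$, so each is $O(\tau)$. This proves the assertion about $A_k$ for $k<n$, with $u_k=\frac12(a_k^++a_k^-)$.

The hypotheses are symmetric in $A_1,\dots,A_n$. So the assertion also holds for $A_n$, with some $u_n=O(\delta_0)$. The union of the sets \eqref{eq:three} now differs from $[-H,H]+\sum_ku_k$ by a set of measure $O(\tau)$. Since $B$ contains this union up to measure $O(\tau)$, and $|B|=2H$, the assertion about $B$ follows.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:stable}}
Let $(\cL,\br)$ be weakly admissible. By Lemma~\ref{lem:local}, we may assume that $|E_j\sd E_j^\star|\le\delta$ for all $j$, with $\delta$ as small as we please. Then $\cD(\bE)\le C\delta$ by \eqref{eq:lip}. It suffices to show that $\dorb\le C\tau$ for every sufficiently small $\tau>0$ satisfying $\cD(\bE)\le\tau^p$.

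By \eqref{eq:split} and the product structure, $\cD_\alpha(\bE)\le C\tau^p\le C\tau^2$ for every block $\alpha$. In particular $|\Omega_\alpha(\bE)|\ge c$. Apply the strictly admissible case to each large block, and translate in the corresponding variables $x_\alpha$. This makes $|E_i\sd E_i^\star|\le C\tau$ for all $i$ in large blocks, and it leaves the sets belonging to singleton blocks unchanged.

Fix $j\notin J_1$ and let $n=|\cA_j|$. For each $\alpha\in\cA_j$ there is a set $A_\alpha$ such that
\begin{gather*}
\nu_{j\alpha}\ge c\tau^{\kappa_{j\alpha}-1}\one_{A_\alpha},\qquad|A_\alpha|\ge2h_{j\alpha}-C\tau,\\
|A_\alpha\sd[-h_{j\alpha},h_{j\alpha}]|\le C(\delta+\tau).
\end{gather*}
For large $\alpha$ this is Lemma~\ref{lem:density}. If $\alpha=\{i\}$ and $L_{j\alpha}=\lambda L_i$, then $\kappa_{j\alpha}=1$ and we take $A_\alpha=\lambda E_i$. Let $\varphi$ be the convolution of the $n$ functions $\one_{A_\alpha}$. By \eqref{eq:add} and \eqref{eq:escape}, and because $p\ge\kappa_j$,
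\begin{equation}\label{eq:phi}
\int_{\R\setminus E_j}\varphi\le C\tau^{\,p-(\kappa_j-n)}\le C\tau^n .
\end{equation}
When $n\ge2$, Lemma~\ref{lem:sum} therefore applies with $B=E_j$.

Every singleton block $\{i\}$ occurs in some $\cA_j$ with $n\ge2$. Hence $E_i$ is within $C\tau$ of an interval of length $2r_i$. Translating in these variables as well, we arrange that $|E_i\sd E_i^\star|\le C\tau$ for all $i\in J_1$.

Now repeat the construction for the translated tuple and for an arbitrary $j\notin J_1$. This time every $A_\alpha$ is within $C\tau$ of $[-h_{j\alpha},h_{j\alpha}]$. If $n\ge2$, the numbers $u_k$ of Lemma~\ref{lem:sum} are consequently $O(\tau)$, and so $|E_j\sd E_j^\star|\le C\tau$. If $n=1$, the same bound follows directly from \eqref{eq:phi}. This proves \eqref{eq:stable}.

\smallskip
To see that $p$ is optimal, form $\bE$ from $\bE^\star$ by translating one interval $E_j^\star$ by a small $s>0$. Because $L_j$ is a linear combination of the other forms, $\dorb\ge cs$. For strictly admissible data, Lemma~\ref{lem:kernel} gives
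\[
\cD(\bE)=\int_{r_j-s}^{r_j}K_j-\int_{r_j}^{r_j+s}K_j=O(s^2).
\]
For weakly admissible data, choose $j$ with $\kappa_j=p$. Then $j\notin J_1$, so $\cD(\bE)=|\cK\cap\{L_j>r_j-s\}|$. Writing points of $\cK$ as convex combinations of vertices shows that this cap lies within distance $Cs$ of $F_j$. Its volume is therefore $O(s^p)$. The proofs of Theorems~\ref{thm:stable} and \ref{thm:unique} are complete. \qed

\section{Higher dimensions}

Let $d\ge2$ from now on. For a unit vector $\theta$ and $y\in\theta^\perp$, the slice of a set $E$ is $E^y=\{u\in\R:y+u\theta\in E\}$.

\subsection{Midpoints of chords}
We need a local version of the classical characterization of ellipsoids by midpoints of parallel chords. A local characterization plays the same role in \cite{burchard}. The reduction to plane sections is also classical; see \cite{soltan} and the references there.

\begin{lemma}\label{lem:ellipsoid}
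For each $\rho\in(0,\frac14]$ there is $\sigma\in(0,\frac14]$ with the following property. Let $E$ be measurable, with $(1-\sigma)\B\subset E\subset(1+\sigma)\B$. Suppose that for every unit vector $\theta$ there is an affine function $c_\theta$ on $\theta^\perp$ such that, for almost every $|y|<\rho$, the slice $E^y$ is an interval with center $c_\theta(y)$. Then $E$ is an ellipsoid.
\end{lemma}

\begin{proof}
\emph{Regularity.} Let $D$ be the set of density points of $E$. Let $x\in D$, $|b|<\rho$, and $z\in[b,x]$. By the hypothesis in the direction of $x-b$, for almost every small $w$ the relation $x+w\in E$ implies $z+w\in E$. Hence $z\in D$.

Thus $D$ is star-shaped with respect to every point of the open ball of radius $\rho$. It follows that for $x\in\overline D$ and $|b|<\rho$, the segment $[b,x)$ lies in the interior of $D$. So each ray from such a point $b$ meets $\partial D$ exactly once, and by compactness the point of intersection depends continuously on the ray. In particular, the midpoint of the chord of $D$ over $y$ is given by $c_\theta(y)$ for \emph{every} $|y|<\rho$.

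\smallskip
\emph{Plane sections.} Let $\Pi$ be a two-dimensional subspace, and let $\Gamma$ be the simple closed curve $\partial D\cap\Pi$. For a unit vector $\theta\in\Pi$, define an affine involution of $\Pi$ by
\[
R_\theta(y+u\theta)=y+(2c_\theta(y)-u)\theta .
\]
It interchanges the endpoints of each chord with direction $\theta$ that passes at distance less than $\rho$ from $0$. In the six-dimensional space of polynomials on $\Pi$ of degree at most two, those invariant under $R_\theta$ form a subspace of dimension four, spanned by $1,y,y^2,(u-c_\theta(y))^2$. Any two such subspaces intersect in dimension at least two.

Fix $\theta$, use the coordinates $(y,u)$, and let $\Gamma_\theta$ be the arc of $\Gamma$ on which $|y|\le\rho/2$ and $u>0$. It is the graph of a continuous function of $y$. Let $\theta'=(\sin\phi,\cos\phi)$ with $\phi>0$ small. The chords in question have lengths between $\sqrt2$ and $\frac52$. Hence $R_{\theta'}R_\theta$ carries each point of $\Gamma_\theta$ to a point of $\Gamma$ with $u>0$, increasing $y$ by an amount between $\sin\phi$ and $3\sin\phi$. The orbit of the left endpoint of $\Gamma_\theta$ thus traverses this arc in steps of size comparable to $\phi$.

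By the dimension count, some nonzero polynomial of degree at most two is invariant under both involutions and vanishes at that endpoint. It then vanishes on the whole orbit. Normalize these polynomials, and let $\phi\to0$ along a subsequence. The limit is a nonzero polynomial $P_\theta$ of degree at most two that vanishes on $\Gamma_\theta$.

A polynomial of degree at most two that vanishes on an arc of the unit circle is a multiple of $y^2+u^2-1$. By compactness, if $\sigma$ is small enough in terms of $\rho$, then the zero set of $P_\theta$ is an ellipse. The interiors of the arcs $\Gamma_\theta$ cover the connected curve $\Gamma$, and two ellipses with an arc in common coincide. So $\Gamma$ is an ellipse surrounding $0$.

\smallskip
\emph{Conclusion.} Let $N$ be the gauge function of $D$. Define $\ell(x)=\frac12(N(x)-N(-x))$ and $Q(x)=N(x)N(-x)$. An ellipse surrounding the origin has an equation $Q_0+2\ell_0=1$, with $Q_0$ a positive definite quadratic form and $\ell_0$ linear, and its gauge is $\ell_0+(\ell_0^2+Q_0)^{1/2}$. Thus on every two-dimensional subspace, $\ell$ is linear and $Q$ is a positive definite quadratic form. Therefore $\ell$ is linear on $\R^d$, and $Q$, which satisfies the parallelogram law, is a positive definite quadratic form on $\R^d$. Finally, $\overline D=\{Q+2\ell\le1\}$.
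\end{proof}

\subsection{Strictly admissible data}

\begin{proposition}\label{prop:strict}
If $\cL$ is irreducible and $(\cL,\br)$ is strictly admissible, then every maximizer of size $\br$ has the form $E_j=r_j\psi(\B)+L_j(v)$, with $\psi\in\Sl(d)$ and $v\in(\R^d)^m$.
\end{proposition}

\begin{proof}
Call tuples of this form standard. We first treat a maximizer with $\max_j|E_j\sd E_j^\star|\le\delta$, where $\delta$ is small.

\smallskip
\emph{The sets are uniformly close to balls.} Given $\sigma>0$, we claim that for small enough $\delta$,
\begin{equation}\label{eq:sandwich}
(1-\sigma)r_j\B\subset E_j\subset(1+\sigma)r_j\B .
\end{equation}
Suppose that the second inclusion fails. Move a small part of $E_j\setminus(1+\sigma)r_j\B$ into $E_j^\star\setminus E_j$. By \eqref{eq:lip}, $\Phi$ increases by at least the measure moved times $K_j(r_j)-K_j((1+\sigma)r_j)-C\delta$. This is positive by Lemma~\ref{lem:kernel}, contradicting maximality. The first inclusion is proved in the same way.

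\smallskip
\emph{Each set is an ellipsoid.} Fix a unit vector $\theta$. By Fubini's theorem, $\Phi(\bE)$ is the integral over $y\in(\theta^\perp)^m$ of the one-dimensional functional applied to the slices $(E_j^{L_j(y)})_{j\in J}$. Steiner symmetrization cannot increase $\Phi(\bE)$, so these slices achieve equality in the one-dimensional inequality for almost every $y$. Let
\[
U=\{y\in(\theta^\perp)^m:|L_j(y)|<\rho_0\text{ for all }j\}.
\]
If $\rho_0$ and $\sigma$ are small, independently of $\theta$, then by \eqref{eq:sandwich} the slices have a strictly admissible size for $y\in U$. By Theorem~\ref{thm:unique}, almost every slice of $E_j$ over $L_j(U)$ is an interval. Moreover, the centers $c_j$ of these intervals, which are bounded measurable functions, satisfy
\begin{equation}\label{eq:centers}
\sum_{j\in S}\lambda_jc_j(L_j(y))=0\qquad\text{for almost every }y\in U,
\end{equation}
for each circuit $S$ with relation $\sum_{j\in S}\lambda_jL_j=0$.

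Given $k\in J$, choose a circuit $S$ containing $k$, and distinct $i,i'\in S\setminus\{k\}$. The forms indexed by $S\setminus\{k\}$ are independent. So there is $z\in\R^m$ with $L_i(z)=1$ and $L_j(z)=0$ for $j\in S\setminus\{k,i\}$, and then $L_k(z)\ne0$. Define $z'$ likewise using $i'$. For $\xi,\xi'\in\theta^\perp$, differentiate \eqref{eq:centers}, in the sense of distributions, in the directions $z\xi$ and $z'\xi'$. Only the term $j=k$ survives, and we obtain $\partial_\xi\partial_{\xi'}c_k=0$ on the convex open set $L_k(U)$.

Thus $c_k$ is affine on $L_k(U)$. This set contains a ball about $0$ whose radius is independent of $\theta$, $\sigma$, and $\delta$. For small $\sigma$, Lemma~\ref{lem:ellipsoid} shows that $E_k$ is an ellipsoid.

\smallskip
\emph{The ellipsoids are compatible.} Write $E_j=\{x:Q_j(x-a_j)\cdot(x-a_j)\le r_j^2\}$, with $Q_j$ symmetric and positive definite and $\det Q_j=1$. Then
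\[
c_j(y)=n_j\cdot(a_j-y),\qquad\text{where }n_j=\frac{Q_j\theta}{Q_j\theta\cdot\theta}.
\]
The linear part of \eqref{eq:centers} gives $\sum_{j\in S}\lambda_j(n_j\cdot\xi)L_j=0$ for each $\xi\in\theta^\perp$. Since the relation carried by a circuit is unique up to a factor, $n_j\cdot\xi$ is independent of $j\in S$. As $n_j\cdot\theta=1$, so is $n_j$. This holds for every $\theta$, so the matrices $Q_j$, $j\in S$, are proportional, and hence equal. By irreducibility, all the $Q_j$ are equal.

The constant part of \eqref{eq:centers}, with $\theta$ varying, now gives $\sum_{j\in S}\lambda_ja_j=0$ for every circuit. Therefore $a_j=L_j(v)$ for some $v$, and $\bE$ is standard.

\smallskip
\emph{General maximizers.} We have shown that every maximizer near $\bE^\star$ is standard. By the symmetries of $\Phi$, the standard tuples form a relatively open subset of the set of maximizers of size $\br$, in the $L^1$ topology. They also form a closed subset. Indeed, if the parameters $(\psi,v)$ tend to infinity, then some $E_j$ meets each fixed ball in measure tending to zero, so there can be no $L^1$ limit. By Lemma~\ref{lem:path}, every maximizer is connected through maximizers to a standard tuple. It is therefore standard.
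\end{proof}

\subsection{All admissible data}
We use the equality case of the Brunn-Minkowski inequality for measurable sets \cite{HM}: if $A,B\subset\R^d$ are $\sigma$-compact, have finite positive measures, and satisfy $|A+B|^{1/d}=|A|^{1/d}+|B|^{1/d}$, then up to null sets they are homothetic convex bodies.

\begin{proof}[Proof of Theorem~\ref{thm:higher}]
Let $\bE$ be a maximizer, and adopt the notation of \S\ref{sec:discard}. By \eqref{eq:split}, $\bE$ restricts to a maximizer on each block $\alpha$ of $J_1$. If $\alpha$ is large, then by Proposition~\ref{prop:strict} we may translate so that $E_i=r_i\cC_\alpha$ for $i\in\alpha$, where $\cC_\alpha$ is a centered ellipsoid. If $\alpha=\{i\}$, define $\cC_\alpha=r_i^{-1}E_i$.

Let $j\notin J_1$. For $\alpha\in\cA_j$, put
\[
A_\alpha=L_{j\alpha}(\Omega_\alpha(\bE))=h_{j\alpha}\varepsilon_{j\alpha}\cC_\alpha .
\]
Here $\varepsilon_{j\alpha}=1$ for large $\alpha$, by the observation following \eqref{eq:Kd}. If $\alpha=\{i\}$ and $L_{j\alpha}=\lambda_{ji}L_i$, then $\varepsilon_{j\alpha}$ is the sign of $\lambda_{ji}$. In both cases $\nu_{j\alpha}>0$ almost everywhere on $A_\alpha$. By \eqref{eq:escape}, $\nu_j=0$ almost everywhere outside $E_j$. If $|\cA_j|=1$, it follows that $E_j=A_\alpha$.

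Suppose that $|\cA_j|\ge2$. Choose $\sigma$-compact subsets $A_\alpha'\subset A_\alpha$ of full measure that consist of density points. The convolution of two indicator functions is continuous, and is positive at every sum of density points. By induction, $\nu_j>0$ on $\sum_\alpha A'_\alpha$. So this sumset lies in $E_j$ up to a null set. On the other hand, \eqref{eq:add} says that $|E_j|^{1/d}=\sum_\alpha|A_\alpha|^{1/d}$. Hence every pair of the sets $A_\alpha'$ achieves equality in the Brunn-Minkowski inequality. The $A_\alpha$ are thus homothetic convex bodies, and $E_j$ is their sum.

In particular, every $\cC_\alpha$ is a convex body. Translate in the singleton variables so that all of them have centroid $0$. They all have measure $|\B|$, so we conclude that
\begin{equation}\label{eq:shapes}
E_j=r_j\varepsilon_{j\alpha}\cC_\alpha\qquad\text{for all }j\notin J_1\text{ and }\alpha\in\cA_j .
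\end{equation}
Join two blocks if they belong to a common $\cA_j$. The resulting graph is connected, since otherwise $\cL$ would split into two subfamilies depending on disjoint sets of variables. So there are a single convex body $\cC$ and signs $\sigma_j$ such that $E_j=\sigma_jr_j\cC$ for all $j\in J$.

If $\cK$ is not a parallelepiped, then some block is large, and $\cC$ is a centered ellipsoid. The tuples in (a) are maximizers by symmetry, so this case is complete.

If $\cK$ is a parallelepiped, then $J_1$ indexes a basis. We have $L_j=\sum_i\lambda_{ji}L_i$ and $r_j=\sum_i|\lambda_{ji}|r_i$, with sums over $J_1$. Either $\cC=-\cC$, or else \eqref{eq:shapes} forces $\sigma_j=\sigma_i\operatorname{sgn}\lambda_{ji}$ whenever $\lambda_{ji}\ne0$. In the latter event, the point $q'$ defined by $L_i(q')=\sigma_ir_i$ for $i\in J_1$ satisfies $L_j(q')=\sigma_jr_j$ for all $j\in J$. This is impossible in case (b), so there $\cC=-\cC$.

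In case (c), the equality $|L_j(q)|=r_j$ means that for each $j$, the nonzero numbers $\lambda_{ji}L_i(q)$ all have the same sign. The same is true of $q'$, so connectedness of the graph gives $q'=\pm q$. Replacing $\cC$ by $-\cC$ if necessary, we obtain $E_j=L_j(q)\cC$. This formula also holds when $\cC=-\cC$.

Conversely, the tuples listed in (b) and (c) satisfy $E_j=\sum_i\lambda_{ji}E_i$ for all $j$, by convexity. Thus $\Omega_{J_1}(\bE)=\Omega(\bE)$. Also $\cD_{J_1}(\bE)=0$, because $J_1$ indexes a basis. By \eqref{eq:split}, these tuples are maximizers.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
Apply \eqref{eq:split} with $J'=J^\circ$. The second term vanishes if and only if (ii) holds. The functional $\Phi_{J^\circ}$ is a product over blocks. A singleton block contributes a factor that depends only on the measure of its set. Every other block is irreducible and admissible. So, by Theorems~\ref{thm:unique} and \ref{thm:higher}, the first term vanishes if and only if (i) holds.
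\end{proof}

\end{document}
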